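\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{curvethm}{Lifting Theorem for Curves}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Fp}{\overline{\mathbb F}_p}\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}\newcommand{\bfG}{\mathbf G}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sym}{Sym}
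\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\title{Overconvergent $F$-isocrystals and $\ell$-adic Sheaves\\ That Do Not Lift to Characteristic Zero.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every prime $p$, we construct an irreducible overconvergent $F$-isocrystal of geometric origin
that is defined neither by a Fuchsian system with rational exponents nor by a twisted Gauss--Manin connection,
even after an arbitrary dominant base change.
Its $\ell$-adic companions do not lift to characteristic zero either.
All these objects become liftable after adding the trivial object of rank one.
\end{abstract}

\section{Introduction.}

Katz \cite{Ka} attached to a hypergeometric datum both a complex differential equation and an $\ell$-adic sheaf over a finite field.
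Miyatani \cite{Mi} proved that the $p$-adic companion of this sheaf is defined by the same differential operator, up to a rescaling of the variable.
An object of characteristic $p$ is thus described by a classical differential equation of characteristic zero.
This article concerns the question of whether such a description always exists.

We allow as much freedom as possible in the choice of the base.
Let $X$ be a smooth variety over a finite field $k$ of characteristic $p$.
A \emph{model} of $X$ consists of a finite extension $K/\bQ_p$ whose residue field contains $k$,
a smooth affine $\cO_K$-scheme $\cY$ with non-empty geometrically connected fibers,
and a dominant $k$-morphism $\varphi\colon Y_0\to X$ from its special fiber.
An integrable connection $M$ on $\cY_K$ induces a connection $M^\dag$ over $\cO(\cY)^\dag[1/p]$,
where $\dag$ denotes the weak completion.
Overconvergent isocrystals on $Y_0$ are connections over the same ring.

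In dimension one the answer is positive.

\begin{curvethm}
Let $X$ be a curve.

\textup{(i)} For every overconvergent $F$-isocrystal $\cE$ on $X$, there exist a model and
a regular singular connection $M$ with rational exponents such that $M^\dag\cong\varphi^*\cE$.

\textup{(ii)} For every lisse $\ell$-adic sheaf $\cE$ on $X$, there exists a model such that $\varphi^*\cE$ extends to a lisse sheaf on $\cY$.
\end{curvethm}

Here (i) follows from semistable reduction \cite{Ke1} and formal GAGA.
It is a variant of the algebraization theorem of Christol and Mebkhout \cite[5.0-10]{CM}, which needs no covering but allows irregular singularities.
Part (ii) follows from Grothendieck's specialization theorem for the tame fundamental group.

We show that both parts fail in higher dimension, already for irreducible objects coming from abelian varieties.
We also exclude the irregular equations that occur in the theory of exponential sums.
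A connection on a smooth variety $Y$ of characteristic zero is called \emph{twisted Gauss--Manin} if, on a dense open subset,
it is a subquotient of a cohomology module of $\pi_+(\cO_Z,d+df)$ for some smooth variety $Z$, morphism $\pi\colon Z\to Y$ and function $f\in\cO(Z)$.
We call a connection \emph{classical} if it is twisted Gauss--Manin, or regular singular with rational exponents.
Picard--Fuchs equations and the hypergeometric equations of \cite{Mi}, confluent or not, are classical.

\begin{mainthm}
Let $p$ be a prime. There exist a finite field $k$ of characteristic $p$, a smooth geometrically connected $k$-variety $X$,
an abelian scheme $A$ over $X$, a number field $F$, and a compatible system $(W_\sigma)$ on $X$,
indexed by the embeddings $\sigma\colon F\to\Ql$ for all primes $\ell$ including $p$, with the following properties.
Each $W_\sigma$ is a geometrically irreducible direct summand of $\cH^2(A\times_XA)(1)$ of rank $65$.

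\textup{(i)} If $\ell=p$, there is no model of $X$ with a classical connection $M$ such that $M^\dag\cong\varphi^*W_\sigma$.

\textup{(ii)} If $\ell\neq p$, there is no model of $X$ with a lisse sheaf on $\cY$ whose restriction to $Y_0$
is geometrically isomorphic to $\varphi^*W_\sigma$.

\textup{(iii)} For $W_\sigma\oplus\mathbf 1$, such a connection or sheaf does exist.
It can be taken to be a direct summand of the cohomology of an abelian scheme over a model.
\end{mainthm}

In (i), no compatibility with Frobenius is required.
In particular, the pure motive underlying $(W_\sigma)$ is not the reduction of a motive over any model, whatever field of coefficients is allowed.
We do not know of an earlier example of this kind.

There are two limitations. We do not treat connections that are not classical.
Moreover, our $X$ has dimension greater than $4000$, and we do not know whether there is an example on a surface.
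\vspace{10pt}

We outline the proof.

We first construct an abelian scheme with multiplication by the quaternion algebra of a supersingular elliptic curve $E$.
Its first cohomology is a sum of objects $H^1(E)\otimes V_\sigma$, where $V_\sigma$ is orthogonal of the odd rank $11$.
We take for $W_\sigma$ the traceless part of $\Sym^2V_\sigma$.
By enlarging $F$, we make $W_\sigma$ depend on as many parameters as we wish without changing its rank.

We next show that, in characteristic zero, a classical connection with simple monodromy that depends on very many parameters comes from a Shimura variety.
This uses the factorization theorem of Jost and Zuo and the Ax--Schanuel theorem of Bakker and Tsimerman.

A lift of $W_\sigma$ could have a larger monodromy group than $W_\sigma$, but there are only three possibilities.
In each of them the Shimura variety is of abelian type.
The slopes of an abelian variety lie between $0$ and $1$, and this is incompatible with the slopes of $W_\sigma$.
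\vspace{10pt}

The closest earlier work is that of B\"ultel \cite{Bu}, who constructed abelian schemes in characteristic $p$
with monodromy groups, such as $G_2$, that cannot occur for complex abelian schemes.
Yu \cite{Yu} found non-liftable abelian surfaces with definite quaternion multiplication.
Such examples obstruct the lifting of an abelian scheme with its extra structure.
This alone does not obstruct the lifting of a sheaf or an isocrystal: our $V_\sigma$ does lift.
Van Dobben de Bruyn \cite{vD} constructed a variety that is not dominated by any liftable smooth proper variety.
Our models are affine, so the varieties themselves present no obstruction.

Proposition \ref{prop:shimura} is modeled on the classification in rank two by Corlette and Simpson \cite{CS},
and its first step follows their method.
The idea of applying Ax--Schanuel to a single complex factor of an integral variation appears in the work of Baldi and Ullmo \cite{BU}.
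\vspace{10pt}

The article is organized as follows.
Section 1 collects facts on coefficient objects and models.
Section 2 contains the construction in characteristic $p$.
Section 3 concerns connections over $\bC$ and is independent of the previous sections.
Section 4 proves Main Theorem.

\subsection*{Conventions and Notations.}

We fix an isomorphism $\Ql\cong\bC$ for every prime $\ell$, including $p$.
The field $K$ is enlarged whenever necessary, so that any given algebraic object over $\overline{\bQ}_p\cong\bC$ is defined over $K$.
For a model $\cY$, we put $Y=\cY\otimes_{\cO_K}\bC$. All connections are integrable.

A \emph{coefficient object} is a lisse $\Ql$-sheaf if $\ell\neq p$, and an overconvergent $F$-isocrystal with coefficients in $\overline{\bQ}_p$ if $\ell=p$.
The word ``geometric'' refers to base change to $\Fp$ in the first case and to forgetting Frobenius in the second.
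We write $G(\cE)$ for the geometric monodromy group.
The \emph{slopes} at a closed point $x$ are the $p$-adic valuations of the Frobenius eigenvalues,
taken through the fixed isomorphisms and normalized so that $\#k(x)$ has valuation $1$.

For an abelian scheme $A$, we denote by $\cH^i(A)$ its relative cohomology.
For $\ell=p$ it is overconvergent by \cite{Et}.

\section{Coefficient Objects and Models.}

\subsection{Two theorems on coefficient objects.}

\begin{theorem}[{\cite[Theorem 1.2.1 and \S3.4]{DA}}]\label{thm:indep}
Let $(\cE_\sigma)$ be a compatible system of pure coefficient objects on a smooth geometrically connected variety over a finite field.
Then the groups $G(\cE_\sigma)^\circ$ are semisimple.
Over $\bC$, these groups and their tautological representations do not depend on $\sigma$.
\end{theorem}

\begin{theorem}[{\cite{Ke2}}]\label{thm:ff}
On a smooth variety, the functor from overconvergent $F$-isocrystals to convergent $F$-isocrystals is fully faithful.
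\end{theorem}

\subsection{Models.}

\begin{lemma}\label{lem:model}
\textup{(i)} Let $\cZ$ be a flat $\cO_K$-scheme of finite type, and let $Z$ be an irreducible component of its geometric special fiber.
After enlarging $K$, there exist a smooth affine $\cO_K$-scheme $\cZ'$ with geometrically connected fibers and a morphism $\cZ'\to\cZ$
such that the special fiber of $\cZ'$ dominates $Z$.

\textup{(ii)} Let $\cY$ be a model of $X$, and let $Y'\to Y$ be \'etale with $Y'$ connected and non-empty.
Then there exists a model $\cY'$ over $\cY$ whose generic fiber is an open subset of $Y'$.
\end{lemma}

\begin{proof}
(i) By Epp's theorem \cite{Ep}, after enlarging $K$, the special fiber of the normalization of $\cZ_{\mathrm{red}}$
is reduced at a point above the generic point of $Z$.
The residue field of $K$ is perfect, so the normalization is smooth over $\cO_K$ at this point.
Take a small affine neighborhood, after a further unramified extension.

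(ii) Apply this construction to the normalization of $\cY$ in the function field of $Y'$, and shrink.
\end{proof}

We call the passage from $\cY$ to $\cY'$ \emph{refining} the model.

\begin{definition}
Let $\cY$ be a smooth affine $\cO_K$-scheme with geometrically connected fibers, and let $\cE$ be a coefficient object on $Y_0$.
If $\ell=p$, a \emph{lift} of $\cE$ is a connection $M$ on $\cY_K$ with $M^\dag\cong\cE$ as connections,
and $G(M)$ denotes its differential Galois group over $\bC$.
If $\ell\neq p$, a \emph{lift} of $\cE$ is a lisse sheaf $M$ on $\cY$ whose restriction to $Y_0$ is geometrically isomorphic to $\cE$,
and $G(M)$ denotes the Zariski closure of its monodromy on $Y$.
\end{definition}

Lifts are compatible with pull-back along morphisms of such $\cO_K$-schemes.

\begin{lemma}\label{lem:groups}
Let $M$ be a lift of $\cE$. Then $G(\cE)\subset G(M)$, and passing to the special fiber corresponds to restricting representations to $G(\cE)$.
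If $\ell\neq p$, the local system $M|_Y$ is quasi-unipotent at infinity.
\end{lemma}

\begin{proof}
If $\ell=p$, the functor $N\mapsto N^\dag$ is an exact tensor functor that sends $M$ to $\cE$. It therefore induces a closed immersion of Tannaka groups.

If $\ell\neq p$, the scheme $\cY_{\cO_{\overline K}}$ is normal, so its fundamental group is a quotient of that of $\cY_{\overline K}$.
This gives the inclusion.
The last assertion is Grothendieck's monodromy theorem, since a finitely generated extension of $K$ contains only finitely many roots of unity.
\end{proof}

\section{An Orthogonal Compatible System.}

Fix a totally real field $F$, unramified at $p$, of degree $r\geq705$.
Fix an imaginary quadratic field $K_0$ in which $p$ is inert,
and a supersingular elliptic curve $E$ over $\Fp$ with $\cO_{K_0}\subset\End(E)$.
Put $B=\End(E)\otimes\bQ$ and $O=\End(E)\otimes\cO_F$.
Let $*$ be the involution of $O$ that is the quaternion conjugation on $\End(E)$ and the identity on $\cO_F$.

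\subsection{A degenerating abelian variety.}

Put $A_0=E\otimes_\bZ\cO_F^3$.
The trace form on $\cO_F^3$ defines a polarization $\lambda_0$ of $A_0$.
Its degree is prime to $p$, and its Rosati involution induces $*$ on $O$.

Put $\Lambda=O^2$. For $a=(a_1,a_2)\in\Lambda$, let $c(a)\colon A_0^2\to A_0$ be the map $(x_1,x_2)\mapsto a_1x_1+a_2x_2$.
If $\kappa$ is the function field of $A_0^2$, we obtain an $O$-linear map $c\colon\Lambda\to A_0(\kappa)$.

Let $S$ be the quotient of $\Lambda\otimes_\bZ\Lambda$ by the relations
\[
a\otimes b=b\otimes a,\qquad \beta a\otimes b=a\otimes\beta^*b\quad(\beta\in O).
\]
An element of $\Hom(S,\bR)$ amounts to a Hermitian $2\times2$ matrix over the Hamilton quaternions for each real place of $F$.
Hence $S$ has rank $6r$, and the positive definite forms on $\Lambda_\bR$ make up a non-empty open cone in $\Hom(S,\bR)$.
Choose a basis $s_1,\dots,s_{6r}$ of $S$ modulo torsion.
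Choose a positive definite $\gamma\in\Hom(S,\bR)$ such that the $\gamma(s_i)$ are linearly independent over $\bQ$.

Let $\mathcal P$ be the Poincar\'e bundle of $A_0$.
The rigidified line bundle $(c(a),\lambda_0c(b))^*\mathcal P^{-1}$ on $A_0^2$ is biadditive in $(a,b)$ and satisfies the relations defining $S$.
An isomorphism of rigidified line bundles is unique if it exists.
Therefore the non-zero vectors in the geometric generic fibers of these bundles form a commutative extension of $S$ by $\overline\kappa^\times$.
This extension splits because $\overline\kappa^\times$ is divisible.
Choose a splitting $\tau_0$. It is defined over a finite extension $\kappa'$ of $\kappa$.

Let $\Omega$ be the completion of $\kappa'(t_1,\dots,t_{6r})$ for the valuation that is trivial on $\kappa'$ and takes the value $\gamma(s_i)$ at $t_i$.
Let $q\colon S\to\Omega^\times$ be the homomorphism that kills torsion and sends $s_i$ to $t_i$.
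Then $\tau=q\tau_0$ is a symmetric trivialization of the biextension $(c\times\lambda_0c)^*\mathcal P^{-1}$ over $\Omega$,
and its valuation is the positive definite form $\gamma$.

Let $J$ be the extension of $A_0$ by the torus $\Hom(\Lambda,\Gm)$ defined by $\lambda_0c$.
The trivialization $\tau$ lifts $c$ to a map $\Lambda\to J(\Omega)$.
By Raynaud's uniformization theory \cite{BL}, the quotient
\[
A_\Omega=J/\Lambda
\]
is an abelian variety of dimension $11r$, and $(\mathrm{id}_\Lambda,\lambda_0)$ induces a polarization of it of degree prime to $p$.
Its torsion group schemes are those of the $1$-motive $[\Lambda\to J]$.

Let $\beta\in O$ act on $\Lambda$ and $A_0$ naturally, and on the character group of the torus by $\beta^*$.
By the second relation defining $S$, this gives an action of $O$ on $A_\Omega$, on which the Rosati involution is $*$.

These data descend to a finitely generated subfield of $\Omega$.
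Spreading out, we obtain a polarized abelian scheme $A$ with an $O$-action over a smooth geometrically connected variety $X$ over a finite field $k$,
with $\Fp(X)\subset\Omega$.
We take $k$ so large that $E$ and its endomorphisms are defined over $k$.
The Frobenius of $E$ is then an integer $\pm\sqrt{\#k}$.

\subsection{Monodromy, slopes and variation.}

\begin{definition}
For $\sigma\colon F\to\Ql$, let $\cH^1(A)_\sigma$ be the part of $\cH^1(A)$ on which $F$ acts through $\sigma$, and put
\[
V_\sigma=\Hom_B\big(H^1(E),\cH^1(A)_\sigma\big).
\]
\end{definition}

Since $B\otimes\Ql$ is a matrix algebra, we have $\cH^1(A)_\sigma=H^1(E)\otimes V_\sigma$.
Thus $(V_\sigma)$ is a compatible system of rank $11$, pure of weight $0$.
The polarization forms on $\cH^1(A)_\sigma$ and $H^1(E)$ are alternating and induce the same involution on $B$.
They therefore give a non-degenerate \emph{symmetric} form $V_\sigma\otimes V_\sigma\to\mathbf1$.
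We define $W_\sigma$ to be the kernel of $\Sym^2V_\sigma\to\mathbf 1$, so that
\begin{equation}\label{eq:W}
\Sym^2V_\sigma=W_\sigma\oplus\mathbf1 .
\end{equation}
Because $H^1(E)^{\otimes2}(1)$ is trivial, $W_\sigma$ is a direct summand of $\cH^2(A\times_XA)(1)$.

\begin{proposition}\label{prop:V}
Let $Y_0$ be a smooth geometrically connected variety over a finite extension of $k$, and let $\varphi\colon Y_0\to X$ be dominant.

\textup{(i)} We have $G(\varphi^*V_\sigma)^\circ=\SO_{11}$. In particular, $\varphi^*W_\sigma$ is geometrically irreducible.

\textup{(ii)} On a dense open subset of $X$, the slopes of $V_\sigma$ are $-\frac12,0,\frac12$ with multiplicities $4,3,4$.

\textup{(iii)} Let $h\colon Y_0\to\bA^s$ be dominant.
Assume that, for every $a\in\bA^s(\Fp)$, every irreducible component of $h^{-1}(a)$
is dominated by a smooth variety on which $V_\sigma$ has finite geometric monodromy. Then $s\geq6r$.
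\end{proposition}

\begin{proof}
(i) By Theorem \ref{thm:indep}, we may assume that $\ell\neq p$.
The image of $\pi_1(Y_{0,\Fp})$ in $\pi_1(X_{\Fp})$ is open, so we may also assume that $Y_0=X$.

The Tate module $T_\ell A_\Omega$ has an $O$-stable self-dual filtration with graded pieces
$\Hom(\Lambda,\bZ_\ell(1))$, $T_\ell A_0$ and $\Lambda\otimes\bZ_\ell$.
It gives a flag $I\subset I^\perp$ in the stalk of $V_\sigma$, with $I$ isotropic of dimension $4$.
As $\Omega$ contains $\Fp$, its Galois group acts trivially on the graded pieces.
It therefore acts through the unipotent radical $N$ of the stabilizer of $I$ in $\SO_{11}$.

The abelianization of $N$ is the $\sigma$-part of $\Hom_O(\Lambda,T_\ell A_0)\otimes\Ql=T_\ell(A_0^2)\otimes\Ql$.
The Galois group maps to it by the Kummer cocycle of the generic point of $A_0^2$.
Multiplication by $\ell^n$ is a connected Galois covering of $A_0^2$, and $\kappa'$ is algebraically closed in $\Omega$.
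Hence this cocycle has open image in $T_\ell(A_0^2)$.
A subgroup of a unipotent group that is dense in the abelianization is dense, so $N\subset G(V_\sigma)^\circ$.

The Lie algebra $\mathfrak h$ of $G(V_\sigma)$ is semisimple, so it has an $\mathfrak h$-stable complement $\mathfrak m$ in $\mathfrak{so}_{11}$.
If $\mathfrak m\neq0$, it contains a non-zero vector fixed by $N$.
But in a simple Lie algebra, the centralizer of the nilradical of a proper parabolic subalgebra is contained in that nilradical.
This vector would thus lie in $\mathfrak h$. Hence $\mathfrak m=0$.

(ii) The $p$-divisible group of $A_\Omega$ has an $O$-stable filtration with graded pieces
$\Hom(\Lambda,\mu_{p^\infty})$, $A_0[p^\infty]$ and $\Lambda\otimes\bQ_p/\bZ_p$.
So the generic slopes of $\cH^1(A)_\sigma$ are $1,\frac12,0$ with multiplicities $8,6,8$, for every $\sigma\colon F\to\overline\bQ_p$.
The Newton polygon is constant on a dense open subset, and $H^1(E)$ has slope $\frac12$.
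The case $\ell\neq p$ follows by compatibility.

(iii) Fix a prime $\ell\neq p$ and work over $\Fp$.
By Theorem \ref{thm:indep}, the hypothesis holds for all embeddings $\sigma$, and hence for $T_\ell A$.
Replacing $Y_0$ by a finite \'etale covering, we may assume that $A[\ell^2]$ is constant on $Y_0$.
The monodromy group of $T_\ell A$ is then a torsion-free pro-$\ell$ group.
So each covering $A[\ell^n]$ splits over the generic point of every component of every closed fiber of $h$.
The number of geometric irreducible components of the fibers of a morphism is generically constant,
so the same holds for the geometric generic fiber of $h$.
Consequently the Galois group of $L=\Fp(Y_0)$ acts on $T_\ell A$ through that of $L_1$,
where $L_1$ is the separable closure of $\Fp(\bA^s)$ in $L$.

Recall that the maximal pro-$\ell$ quotient of the inertia group of a valuation with value group $\Gamma$
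is $\Hom(\Gamma,\bZ_\ell(1))$, functorially in the valued field.
For $\Omega$ this quotient is $\Hom(S,\bZ_\ell(1))$.
It acts faithfully on $T_\ell A_\Omega$, through its inclusion in $\Hom(\Lambda\otimes\Lambda,\bZ_\ell(1))$.
Let $w$ be the restriction of the valuation of $\Omega$ to $\Fp(X)$.
The image of the inertia group of $w$ then contains $\bZ_\ell^{6r}$.

Extend $w$ to $L$, first by the Gauss valuation on a purely transcendental extension and then through a finite extension.
The value group grows by a finite index, so the image of inertia still has rank at least $6r$.
On the other hand, the value group of the induced valuation of $L_1$ has rational rank at most the transcendence degree $s$ of $L_1$.
Hence $6r\leq s$.
\end{proof}

\subsection{The possible monodromy groups of a lift.}

We write $[\mu]$ for the irreducible representation of $\SO_{11}$ with highest weight $\mu$, and we put $W=[2]$.
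The next lemma is a special case of Dynkin's classification.

\begin{lemma}\label{lem:over}
A connected semisimple group $H$ with $\SO_{11}\subset H\subset\SL(W)$ is $\SO_{11}$, $\SO(W)$ or $\SL(W)$.
\end{lemma}

\begin{proof}
The skew and symmetric parts of $\mathfrak{sl}(W)$ decompose as
\[
\mathfrak{so}(W)=\mathfrak{so}_{11}\oplus[3,1]\qquad\text{and}\qquad[2]\oplus[4]\oplus[2,2].
\]
The last three summands have dimensions $65$, $935$ and $1144$.
The Lie algebra $\mathfrak h$ of $H$ is a sum of some of these five distinct representations.
If it contains $[3,1]$, it contains the maximal subalgebra $\mathfrak{so}(W)$, and we are done.

Otherwise $\mathfrak h=\mathfrak{so}_{11}\oplus\mathfrak p$ is a symmetric decomposition.
Then $\dim\mathfrak p\leq\dim\mathfrak{so}_{11}+\operatorname{rank}\mathfrak h\leq119$, so $\mathfrak p$ is $0$ or $[2]$.
In the second case $\mathfrak h$ is simple of dimension $120$, that is, $\mathfrak{sl}_{11}$ or $\mathfrak{so}_{16}$.
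Neither has an irreducible representation of dimension $65$.
\end{proof}

\section{Connections Depending on Many Parameters.}

In this section, $Y$ is a smooth connected quasi-projective complex variety, and $G$ is a simple adjoint group of dimension $d$.

\begin{definition}
A local system or a connection on $Y$ \emph{factors in dimension at most $n$} if there exist an \'etale morphism $Y'\to Y$,
with $Y'$ connected and non-empty, and a smooth morphism $f\colon Y'\to T$ with $\dim T\leq n$,
such that its monodromy group (respectively, differential Galois group) is finite on every component of every fiber of $f$.
\end{definition}

\subsection{The regular singular case.}

We use the following two theorems.

\begin{theorem}[{Jost--Zuo \cite{JZ}; see also Katzarkov \cite{Kv}}]\label{thm:JZ}
Let $G_1$ be an absolutely simple group over a finite extension $L$ of $\bQ_l$, for some prime $l$.
Let $\pi_1(Y)\to G_1(L)$ be Zariski dense, unbounded and quasi-unipotent at infinity.
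Then it factors in dimension at most the rank of $G_1$.
\end{theorem}

\begin{theorem}[{Bakker--Tsimerman \cite[Theorem 1.1]{BT}}]\label{thm:AS}
Consider a polarized $\bZ$-variation of Hodge structure on $Y$ with algebraic monodromy group $\bfG$.
Let $\Phi\colon\widetilde Y\to D$ be the period map from the universal covering to the weak Mumford--Tate domain of $\bfG$.
Let $Z$ be an algebraic subvariety of the compact dual $\check D$.
If a component of $\Phi^{-1}(Z)$ has smaller codimension in $\widetilde Y$ than $Z$ has in $\check D$,
then its image in $Y$ lies in a proper weak Mumford--Tate subvariety.
\end{theorem}

\begin{proposition}\label{prop:shimura}
Assume that $G$ is of type $A$ or $B$.
Let $\rho\colon\pi_1(Y)\to G(\bC)$ be Zariski dense and quasi-unipotent at infinity, and assume that it does not factor in dimension at most $d$.
Then, on a finite \'etale covering of $Y$, there exists an abelian scheme $\cA$ such that $\End\cH^1(\cA,\bC)$ has the following direct summands:
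$\Ad\rho$ in both types, and $\bigwedge^i\rho$ for all $i\leq m$ if $G=\SO_{2m+1}$.
\end{proposition}

\begin{proof}
\emph{Step 1. The local system $\Ad\rho$ is a complex factor of a polarized $\bZ$-variation.}

Choose $e$ such that the $e$-th powers of the local monodromies of $\rho$ are unipotent.
Let $\mathcal R$ be the closed $\bQ$-subscheme of $\Hom(\pi_1(Y),\SL_d)$ defined by the same condition.
Let $\rho'$ be the generic point of an irreducible component of $\mathcal R$ containing $\Ad\rho$.
We claim that all traces of $\rho'$ are algebraic integers.

Suppose not. The field of definition of $\rho'$ is finitely generated.
We can therefore embed it in a finite extension of some $\bQ_l$ so that some trace is not integral.
Then $\rho'$ is unbounded.
Like its specialization $\Ad\rho$, it is absolutely irreducible on every subgroup of finite index.
On a finite \'etale covering of $Y$, its Zariski closure $G'$ is thus connected and semisimple.
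After enlarging the local field, the projection of $\rho'$ to some absolutely simple adjoint factor $G_1$ of $G'$ is unbounded.

Apply Theorem \ref{thm:JZ} to this projection. We obtain $f\colon Y'\to T$ with $\dim T\leq d$.
We may assume that $f$ is a topological fibration with connected fibers.
The image $\Delta$ of the fundamental group of a fiber is then normal in $\pi_1(Y')$.
A subgroup of finite index of $\Delta$ maps to the kernel of $G'\to G_1$, which centralizes a simple factor of $G'$.
So $\rho'$ is not absolutely irreducible on this subgroup, and neither is $\Ad\rho$.
The Zariski closure of $\rho(\Delta)$ is therefore a proper normal subgroup of $G$, hence trivial.
This contradicts the hypothesis on $\rho$ and proves the claim.

By the claim, every component of $\mathcal R$ through $\Ad\rho$ carries only finitely many characters.
So $\Ad\rho$ and its Galois conjugates are rigid, and their traces are integers of a number field.
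Rigid irreducible local systems that are quasi-unipotent at infinity underlie polarized complex variations of Hodge structure
(\cite[Theorem 10.5]{Mo1}, \cite[\S8]{CS}).
By \cite[Theorem 5]{Si}, whose proof does not use properness, $\Ad\rho$ is a complex factor of a polarized $\bZ$-variation.
Taking an isotypic part, we may assume that all its irreducible complex factors are Galois conjugates of $\Ad\rho$.
Its algebraic monodromy group $\bfG$ is then adjoint and $\bQ$-simple, and $G$ is a simple factor of $\bfG_\bC$.

\medskip
\emph{Step 2. The pair $(\bfG,D)$ is a connected Shimura datum.}

Write $\bfG_\bR=\prod_vG_v$ as a product of simple groups.
Correspondingly, write $D=\prod_vD_v$ and $\Phi=(\Phi_v)$.
We claim that every $\Phi_v$ is generically submersive.

Suppose that $\Phi_v$ is not. Choose a Hodge generic point $y\in\widetilde Y$ at which $\Phi$ and $\Phi_v$ have maximal rank.
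Let $U$ be the component through $y$ of the fiber of $\Phi_v$.
Apply Theorem \ref{thm:AS} with $Z=\{\Phi_v(y)\}\times\prod_{v'\neq v}\check D_{v'}$.
It shows that $\Phi(U)$ lies in a proper weak Mumford--Tate subdomain of $D$.
Since $y$ is Hodge generic, this subdomain is an orbit of a normal $\bQ$-subgroup of the generic Mumford--Tate group.
Since $\bfG$ is $\bQ$-simple, it is a point.
Thus $\Phi$ is constant on $U$, and
\[
\operatorname{rank}\Phi=\operatorname{rank}\Phi_v\leq d .
\]
By \cite[Theorem 1.1]{BBT}, the period map of $Y$ is a dominant algebraic morphism followed by a closed immersion.
The monodromy is finite on its fibers. So $\rho$ factors in dimension at most $d$, a contradiction.

By the claim and Griffiths transversality, the Hodge structure on each $\operatorname{Lie}G_v$ has only the types $(-1,1)$, $(0,0)$ and $(1,-1)$.
The Weil operator is a Cartan involution because the variation is polarized.
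The group $\bfG(\bR)$ is not compact because the monodromy is infinite and preserves a lattice.
These are the axioms of a connected Shimura datum.

\medskip
\emph{Step 3. Construction of $\cA$.}

As $\bfG$ is of type $A$ or $B$, Deligne's construction \cite[2.3.10]{De} gives a Shimura datum of Hodge type with adjoint datum $(\bfG,D)$.
Over $\bC$, the symplectic representation constructed there contains, for each simple factor, a non-trivial irreducible representation
of the simply connected covering of that factor.
In type $B$ this is the spin representation \cite[1.3.9]{De}.

On a finite \'etale covering of $Y$, the monodromy lifts to a neat congruence subgroup of the derived group.
We obtain a holomorphic map to a Siegel modular variety, which is algebraic by Borel's theorem.
Let $\cA$ be the pull-back of the universal abelian scheme.
For a non-trivial representation $P$ of the covering of $G$, the representation $\End P$ contains the adjoint representation.
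For the spin representation of $\mathrm{Spin}_{2m+1}$, we have $\End P=\bigoplus_{i\leq m}\bigwedge^i\bC^{2m+1}$.
This proves the proposition.
\end{proof}

If $\Ad\rho$ is a factor of a Gauss--Manin local system, Step 1 holds automatically.
Theorem \ref{thm:JZ} is thus not needed to exclude lifts by motives.

\subsection{The twisted case.}

\begin{proposition}\label{prop:twisted}
Let $M$ be an irreducible twisted Gauss--Manin connection on $Y$.
Let $G$ be a quotient of its differential Galois group, and let $\ad M$ be the connection associated with the adjoint representation of $G$.
Then $\ad M$ is regular singular with rational exponents, or it factors in dimension at most $d$.
\end{proposition}

\begin{proof}
We freely replace $Y$ by a connected variety \'etale over it.
For a quasi-unipotent regular holonomic module $R$ on $Y\times\bA^1_t$, let $\widehat R$ be its Fourier transform in $t$, with dual variable $z$.
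We use the following standard facts (see \cite{Ma}, \cite[Chapter 12]{Ka}).
\begin{itemize}
\item The Fourier transform is an exact equivalence.
It commutes with direct and inverse images in the direction of $Y$, and with duality up to sign.
It turns convolution into tensor product.
\item After replacing $Y$, the singularities of $R$ are disjoint sections $t=u_i$, and $\widehat R$ is a connection on $Y\times\Gm$.
On $\{y\}\times\Gm$, its exponential factors at $z=\infty$ are the $e^{u_i(y)z}$.
\end{itemize}
In particular, the class of connections $\widehat R|_{Y\times\Gm}$ is stable under tensor products, duals and subquotients.
By definition, $M$ is a constituent of $\cN|_{Y\times\{1\}}$ for an irreducible $\cN$ in this class.

Let $\mathcal G$ be the Galois group of $\cN$.
Let $H$ and $H'$ be the groups of its restrictions to $Y\times\{1\}$ and to $\{y\}\times\Gm$, where $y$ is very general.
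These restrictions are semisimple by Mochizuki's theorem \cite{Mo2}, so $H$ and $H'$ are reductive.

We show that $H$ and $H'$ are normal in $\mathcal G$.
A reductive subgroup is normal if its invariants in every representation form a subrepresentation.
For $H'$, this condition follows from generic base change.
For $H$, note that the direct images of any $\widehat R$ along $Y$ are Fourier transforms of regular holonomic modules on the line.
They are therefore connections on all of $\Gm$.
Hence the formation of the sections horizontal along $Y$ commutes with restriction to $z=1$, which is the required condition.

Replacing $Y$, we may assume that $H$ is connected and that $\mathcal G^\circ$ is the group of $\cN$ on a covering $z=\zeta^e$ of $\Gm$.
By normality, the surjection $H\to G$ extends to $\mathcal G^\circ$.
So $\ad M$ extends to a connection $\cL$ of rank $d$ on $Y\times\Gm$, where $\Gm$ has coordinate $\zeta$.
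The push-forward of $\cL$ to the $z$-line is of the form $\widehat R$.
It has the same exponential factors as $\cL$, so $R$ has at most $d$ singular sections $u_i$.

Let $Z$ be the component through $y$ of the fiber of the map $(u_i)$ from $Y$ to affine space.
Over $Z$, the singularities of $R$ are constant.
By the Riemann--Hilbert correspondence, the simple constituents of $R|_{Z\times\bA^1}$ are then exterior products.
So every constituent of $\cL|_{Z\times\Gm}$ is of the form $R_1\boxtimes R_2$,
where $R_1$ is a regular singular connection on $Z$ with rational exponents.

The image of $H'\cap\mathcal G^\circ$ in $G$ is normal, hence trivial or equal to $G$.
If it is trivial, then $\cL$ is trivial on $\{y\}\times\Gm$.
All the $u_i$ then vanish and $Z=Y$, so $\ad M$ is regular singular with rational exponents.

If the image is $G$, then $\cL$ is irreducible on $\{y\}\times\Gm$.
Hence $\cL|_{Z\times\Gm}=R_1\boxtimes R_2$ with $R_1$ of rank one.
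The Galois group of $(\ad M)|_Z$ then consists of scalars in $\Ad G$, so it is trivial.
By generic base change, the same holds on all fibers over a dense open subset.
Thus $\ad M$ factors in dimension at most $d$.
\end{proof}

\section{Proof of Main Theorem.}

We keep the notation of Section 2.

\subsection{Non-existence of lifts.}

We prove (i) and (ii) together.
Suppose that $\cY$ is a model of $X$ and that $M$ is a lift of $\varphi^*W_\sigma$, classical if $\ell=p$.
These hypotheses are preserved when we refine the model, so we may assume that $G(M)$ is connected.

By Lemma \ref{lem:groups} and Proposition \ref{prop:V} (i), the group $G(M)$ contains $\SO_{11}$, which acts irreducibly.
So $G(M)$ is reductive and its center consists of scalars.
By Lemma \ref{lem:over}, its adjoint quotient $G$ is $\SO_{11}$, $\SO_{65}$ or $\PGL_{65}$. In particular,
\[
d=\dim G\leq4224<6r .
\]
Let $\ad M$ be the object on $Y$ associated with the adjoint representation of $G$.

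\begin{lemma}\label{lem:nofactor}
The object $\ad M$ does not factor in dimension at most $d$.
\end{lemma}

\begin{proof}
Suppose that it does. After refining the model, we have a smooth morphism $f\colon\cY_K\to T$, with $s=\dim T\leq d$,
on whose fibers $\ad M$ has finite monodromy.

The special fiber defines a valuation of $K(\cY)$ whose residue field has transcendence degree $\dim Y$.
The residual transcendence degree of $K(\cY)$ over $K(T)$ is at most $\dim Y-s$.
So there exist $h_1,\dots,h_s\in K(T)$ that are units for this valuation and have algebraically independent residues.
After shrinking $\cY$, they define a flat morphism $h\colon\cY\to\bA^s_{\cO_K}$.
Shrinking further, we may assume that every geometric fiber of $h_K$ is a finite union of fibers of $f$.

Let $a\in\bA^s(\Fp)$, and let $Z$ be an irreducible component of $h^{-1}(a)$.
Enlarge $K$ and lift $a$ to an $\cO_K$-point $\tilde a$.
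Apply Lemma \ref{lem:model} (i) to the flat $\cO_K$-scheme $h^{-1}(\tilde a)$ and to $Z$.
We obtain a smooth $\cO_K$-scheme $\cZ'$ whose generic fiber maps to a fiber of $f$.
The pull-back of $\End M$ to $\cZ'$ therefore has finite monodromy group.
By Lemma \ref{lem:groups}, $\End W_\sigma$ has finite geometric monodromy on the special fiber of $\cZ'$, and hence so does $V_\sigma$.

Proposition \ref{prop:V} (iii) now gives $s\geq6r>d$, a contradiction.
\end{proof}

If $\ell=p$, this lemma and Proposition \ref{prop:twisted} show that $\ad M$ is regular singular with rational exponents.
Its differential Galois group is then the Zariski closure of its monodromy.
For every $\ell$, we can thus apply Proposition \ref{prop:shimura} to the monodromy representation $\pi_1(Y)\to G(\bC)$.
After refining the model, we obtain an abelian scheme $\cA$ over $\cY_K$.

We define a representation $P$ of $G$ and a coefficient object $U$ on $Y_0$ as follows.
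\begin{itemize}
\item If $G=\SO_{11}$, let $P=\bigwedge^4\bC^{11}$ and $U=\varphi^*\bigwedge^4V_\sigma$.
\item Otherwise, let $P$ be the adjoint representation.
Let $U$ be the complement of $\varphi^*\bigwedge^2V_\sigma$ in $\varphi^*\bigwedge^2W_\sigma$, which corresponds to $[3,1]$.
\end{itemize}
In both cases, $U$ is geometrically irreducible and corresponds to a summand of $P|_{\SO_{11}}$.
Its highest weight is $(1,1,1,1)$ or $(3,1)$.
By Proposition \ref{prop:V} (ii),
\begin{equation}\label{eq:slopes}
\text{both $2$ and $-2$ are slopes of $U$ at a general closed point.}
\end{equation}
The object $P(M)$ associated with $P$ is a direct summand of $\End\cH^1(\cA)$ on $Y$.
If $\ell=p$, this is meant in de Rham cohomology, and it follows from the Riemann--Hilbert correspondence.

By the semistable reduction theorem, we may refine the model so that $\cA$ extends to a semi-abelian scheme over $\cY$
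whose special fiber is an extension of an abelian scheme $C$ over $Y_0$ by a split torus. Put
\[
\cE=\End\big(\cH^1(C)\oplus\mathbf1\big).
\]

\begin{lemma}\label{lem:embed}
A constant twist of $U$ is a subobject of $\cE$.
\end{lemma}

\begin{proof}
Assume first that $\ell\neq p$.
Consider a decomposition group, in the absolute Galois group of $\overline K(Y)$, of the valuation defined by the special fiber.
It surjects onto the absolute Galois group of $\Fp(Y_0)$.
Its representation on $H^1(\cA)$ has a filtration whose graded pieces are trivial or $H^1(C)$.
Its representation on $P(M)$ contains $U$.
So $U$ is a geometric constituent of $\cE$.
Since $\cE$ is geometrically semisimple, the space of geometric homomorphisms $U\to\cE$ is non-zero.
An eigenvector of Frobenius in this space gives the required embedding.

Now assume that $\ell=p$.
Over the generic fiber of the $p$-adic completion of $\cY$, we have a uniformization $\cA=J'/\Lambda'$.
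Here $\Lambda'$ is a constant lattice, and $J'$ is an extension of a formal lift of $C$ by a split torus \cite{BL}.
The lattice and the torus give a horizontal filtration on the de Rham cohomology of $\cA$
(see \cite[III.9]{FC} and \cite{CI}).
Its outer graded pieces are trivial connections, and the middle one is the convergent isocrystal $\cH^1(C)$.

By Lemma \ref{lem:groups}, the connection $U$ is a direct summand of $P(M)^\dag$, and hence of $\End\cH^1(\cA)^\dag$.
Pass to the completion, and consider the smallest step of the induced filtration that contains $U$.
Projecting to its graded piece, we get a non-zero horizontal map $U\to\cE$ of convergent isocrystals.
Such maps form a finite-dimensional vector space on which Frobenius acts.
An eigenvector is a non-zero morphism of convergent $F$-isocrystals from a constant twist of $U$ to $\cE$.
It is overconvergent by Theorem \ref{thm:ff}.
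It is injective because $U$ is irreducible as an overconvergent isocrystal.
\end{proof}

The slopes of $\cH^1(C)\oplus\mathbf1$ lie in $[0,1]$, so those of $\cE$ lie in $[-1,1]$.
By Lemma \ref{lem:embed}, any two slopes of $U$ at a closed point differ by at most $2$.
This contradicts \eqref{eq:slopes}, and proves (i) and (ii) of Main Theorem. \qed

\subsection{Lifting after adding a trivial summand.}

The ring $\cO_{K_0}\otimes\cO_F$ acts on $A$.
It is \'etale over $\bZ$ at $p$, and the Rosati involution induces the complex conjugation on it.
Consider the moduli problem of abelian schemes with such an action, a polarization of the given degree prime to $p$, and a full level structure prime to $p$.

This moduli space is smooth over the Witt ring of $k$.
Indeed, the de Rham cohomology is the sum of its eigenspaces for $\cO_{K_0}\otimes\cO_F$, and the polarization pairs these eigenspaces perfectly in distinct pairs.
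By Grothendieck--Messing theory, the deformations are thus governed by a product of Grassmannians.

After replacing $X$ by an affine variety \'etale over it, $A$ defines a morphism from $X$ to this moduli space.
Choose a smooth affine lift of $X$.
By smoothness, the morphism extends to an \'etale neighborhood of the special fiber in this lift.
We obtain a model $\cY$ and an abelian scheme $\cA'$ over $\cY$ that lifts $\varphi^*A$ together with the action of $\cO_{K_0}\otimes\cO_F$.

Choose an embedding $\iota\colon K_0\to\Ql$, and let $M_1$ be the $(\iota,\sigma)$-eigenspace of $\cH^1(\cA')$.
It is a lift of $H^1(E)_\iota\otimes\varphi^*V_\sigma$.
Since $H^1(E)_\iota$ is a constant line, $M_1$ is a lift of $\varphi^*V_\sigma$.
By \eqref{eq:W}, the direct summand $\Sym^2M_1$ of $\cH^2(\cA'\times_\cY\cA')$ is a lift of $\varphi^*(W_\sigma\oplus\mathbf1)$.
This proves (iii). \qed

\begin{thebibliography}{BBT}
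\bibitem[BBT]{BBT} B.~Bakker, Y.~Brunebarbe and J.~Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232 (2023).
\bibitem[BT]{BT} B.~Bakker and J.~Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019).
\bibitem[BU]{BU} G.~Baldi and E.~Ullmo, \emph{Special subvarieties of non-arithmetic ball quotients and Hodge theory}, Ann. of Math. 197 (2023).
\bibitem[BL]{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology 30 (1991).
\bibitem[B\"u]{Bu} O.~B\"ultel, \emph{Construction of abelian varieties with given monodromy}, Geom. Funct. Anal. 15 (2005); arXiv:1305.1024.
\bibitem[CM]{CM} G.~Christol and Z.~Mebkhout, \emph{Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques IV}, Invent. Math. 143 (2001).
\bibitem[CI]{CI} R.~Coleman and A.~Iovita, \emph{The Frobenius and monodromy operators for curves and abelian varieties}, Duke Math. J. 97 (1999).
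\bibitem[CS]{CS} K.~Corlette and C.~Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).
\bibitem[DA]{DA} M.~D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020).
\bibitem[De]{De} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2 (1979).
\bibitem[vD]{vD} R.~van Dobben de Bruyn, \emph{A variety that cannot be dominated by one that lifts}, Duke Math. J. 170 (2021).
\bibitem[Ep]{Ep} H.~Epp, \emph{Eliminating wild ramification}, Invent. Math. 19 (1973).
\bibitem[\'Et]{Et} J.-Y.~\'Etesse, \emph{Descente \'etale des $F$-isocristaux surconvergents et rationalit\'e des fonctions $L$ de sch\'emas ab\'eliens}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
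\bibitem[FC]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of Abelian Varieties}, Springer, 1990.
\bibitem[JZ]{JZ} J.~Jost and K.~Zuo, \emph{Harmonic maps of infinite energy and rigidity results for representations of fundamental groups of quasiprojective varieties}, J. Differential Geom. 47 (1997).
\bibitem[Ka]{Ka} N.~Katz, \emph{Exponential Sums and Differential Equations}, Ann. of Math. Studies 124, 1990.
\bibitem[Kv]{Kv} L.~Katzarkov, \emph{Factorization theorems for the representations of the fundamental groups of quasiprojective varieties and some applications}, arXiv:alg-geom/9402012.
\bibitem[Ke1]{Ke1} K.~Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals on a curve}, Math. Res. Lett. 10 (2003).
\bibitem[Ke2]{Ke2} K.~Kedlaya, \emph{Full faithfulness for overconvergent $F$-isocrystals}, in Geometric Aspects of Dwork Theory, de Gruyter, 2004.
\bibitem[Ma]{Ma} B.~Malgrange, \emph{\'Equations diff\'erentielles \`a coefficients polynomiaux}, Progr. Math. 96, 1991.
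\bibitem[Mi]{Mi} K.~Miyatani, \emph{$p$-adic generalized hypergeometric equations from the viewpoint of arithmetic $\mathcal D$-modules}, arXiv preprint, 2016.
\bibitem[Mo1]{Mo1} T.~Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006).
\bibitem[Mo2]{Mo2} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).
\bibitem[Si]{Si} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem[Yu]{Yu} C.-F.~Yu, \emph{On reduction of moduli schemes of abelian varieties with definite quaternion multiplications}, arXiv:1306.1400.
\end{thebibliography}

\end{document}
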